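\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[matrix,arrow]{xy}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{corA}{Corollary A}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\PaB}{\mathrm{PaB}}
\newcommand{\CoB}{\mathrm{CoB}}
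\newcommand{\GT}{\mathrm{GT}}
\newcommand{\ME}{\mathrm{ME}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Kontsevich's theorem in positive characteristic]{On Kontsevich's formality theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Kontsevich's quantization theorem in characteristic $p$ that holds to all orders: star products on affine space come from the solutions of a deformed Jacobi identity, whose correction terms have degrees $p+1,2p,3p-1,\dots$. On any smooth affine variety, the Hochschild complex is formal in arities less than $p$ and every Poisson bracket has a quantization of order $p$. A symplectic bracket has a quantization of order $p+1$ exactly when its image under the Cartier operator is again a Poisson bracket. The main tool is the pro-$p$ Grothendieck--Teichm\"uller group.
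\end{abstract}
\maketitle

Over a field of characteristic zero, the noncommutative deformations of a smooth affine variety are governed by Kontsevich's formality theorem. It says that the dg Lie algebra of Hochschild cochains is quasi-isomorphic to the Lie algebra of polyvector fields. Deformations therefore come from solutions of the Jacobi identity, and every Poisson bracket has a quantization. Kontsevich proved this with configuration space integrals \cite{K03}, Tamarkin derived it from the formality of the little disks operad $E_2$ \cite{Ta}, and algebraic varieties were treated in \cite{K01,Ye}.

Both proofs divide by arbitrarily large integers. In characteristic $p$, Bezrukavnikov and Kaledin \cite{BK} constructed and classified a special class of quantizations of locally exact symplectic forms, and left the general theory open (see also \cite[Question 1.13]{BKTV}). On the operadic side, Cirici--Horel \cite{CH} for $n=2$ and Boavida de Brito--Horel \cite{BH} for all $n$ showed that $E_n$ is formal modulo $p$ in arities less than $p$. The authors of \cite{BH} expressed the hope that this would lead to a version of Kontsevich's theorem in characteristic $p$. We prove such a version and locate the exact order at which the classical statement breaks down.

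\medskip
Let $k$ be a field of characteristic $p>0$ and let $A$ be a smooth $k$-algebra, with product $m$. We write $\Theta^j=\Hom_A(\Omega^j_A,A)$ for the polyvector fields, viewed as alternating multiderivations, and $D^j$ for the normalized polydifferential Hochschild cochains. We write $\alt$ for antisymmetrization, without denominators. The Jacobiator of a bivector $\pi$ is the trivector
\[J(\pi)(a,b,c)=\pi(a,\pi(b,c))+\pi(b,\pi(c,a))+\pi(c,\pi(a,b)).\]
We say that $A$ \emph{has coordinates} if it is \'etale over $k[x_1,\dots,x_d]$. This always holds Zariski locally. An \emph{Artin ring} is a commutative Artin local $k$-algebra $(R,\mm)$ with residue field $k$.

\begin{thma}
Suppose that $A$ has coordinates. There are polydifferential operators
\[U_n:\Theta^2\to D^2\quad(n\geq1),\qquad J_n:\Theta^2\to\Theta^3\quad(n>2,\ n\equiv 2\bmod (p-1)),\]
homogeneous of degree $n$ and with $\alt\circ U_1=\id$, such that the following holds for every Artin ring $(R,\mm)$.
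\begin{enumerate}
\item For $\pi\in\mm\otimes\Theta^2$, the product $m+\sum_nU_n(\pi)$ on $R\otimes A$ is associative if and only if
\[J(\pi)+J_{p+1}(\pi)+J_{2p}(\pi)+J_{3p-1}(\pi)+\dots=0.\]
\item Every flat associative deformation of $A$ over $R$ is isomorphic to one of these.
\end{enumerate}
\end{thma}

General deformation theory gives an equation with a term in every degree, and Kontsevich's theorem removes all terms but the first in characteristic zero. Theorem A removes all those whose degree is not $2$ modulo $p-1$.

A \emph{quantization of order $N$} of a Poisson bracket $\pi$ is an associative $k[\hbar]$-bilinear product $*$ on $A[\hbar]/\hbar^{N+1}$ that deforms $m$ and satisfies $a*b-b*a\equiv\hbar\,\pi(a,b)$ modulo $\hbar^2$. A \emph{quantization} is such a product on $A[[\hbar]]$. In the graded case the correction terms may vanish for degree reasons, and we get an effective existence theorem.

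\begin{corA}
Grade $k[x_1,\dots,x_d]$ so that $0<\deg x_i\leq M$, and let $\pi$ be a Poisson bracket that lowers degrees by at least $s>0$. If $(p+1)s>3M$, then $\pi$ has a quantization.
\end{corA}

Below the first correction term, coordinates are not needed.

\begin{thmb}
Let $A$ be any smooth $k$-algebra.
\begin{enumerate}
\item The Hochschild dg Lie algebra $D[1]$ is formal in arities less than $p$. That is, there are maps $V_n:\Theta[1]^{\otimes n}\to D[1]$, for $1\leq n<p$, that satisfy the equations of an $L_\infty$-morphism in these arities, and $V_1$ is a quasi-isomorphism.
\item Every Poisson bracket on $A$ has a quantization of order $p$.
\end{enumerate}
\end{thmb}

For symplectic brackets we can say exactly what happens at the next order. Assume that $k$ is perfect, and let $\pi$ be the bracket of a symplectic form $\omega$. Let $H_a=\pi(a,-)$ and let $C$ be the Cartier operator on closed forms. Define a bivector $C\pi$ by
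\[(C\pi)(a,b)=(C\omega)(H_a,H_b).\]

\begin{thmc}
A symplectic bracket $\pi$ has a quantization of order $p+1$ if and only if $C\pi$ satisfies the Jacobi identity. If $A$ has coordinates, the class of the first correction term in Poisson cohomology is given by
\[C\big(J_{p+1}(\pi)\big)=-J(C\pi).\]
\end{thmc}

The condition fails in dimension four for every prime (Example \ref{ex}). So the order $p$ in Theorem B is optimal, and the term $J_{p+1}$ cannot be removed from Theorem A. We do not compute $J_n$ for $n>p+1$, we do not know whether Theorem A holds without coordinates, and we do not treat the higher Hochschild complexes that are also mentioned in \cite{BH}.

\subsection*{Our approach}
Passing to the opposite algebra is a symmetry of the deformation problem that multiplies brackets by $-1$. Our key result provides such a symmetry for every element of $\FF_p^\times$. Let $F(\gamma)\in\mm\otimes D^3$ be the associator of $m+\gamma$, and let $\rho_u:D\to D$ be the $A$-linear map that rescales every partial derivative by $u$.

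\begin{thmd}
Suppose that $A$ has coordinates, and let $u\in\FF_p^\times$. There are a formal automorphism $\Psi$ of $D^2$ and a formal family $\Psi'_\gamma$ of linear automorphisms of $D^3$, both polydifferential and with leading term $u^{-1}\rho_u$, such that
\[F(\Psi(\gamma))=\Psi'_\gamma(F(\gamma)).\]
\end{thmd}

The leading term acts by $u$ on $\Theta^2$ and by $u^2$ on $\Theta^3$. After linearizing the symmetry, a term of degree $n$ in the deformation equation can only survive if $u^n=u^2$, which gives Theorem A. The same argument proves Theorem B locally. To globalize, we express formality by a linear equation, following Kaledin and Lunts \cite{Ka,Lu}, and we use partitions of unity by $p$-th powers.

To construct $\Psi$, we show that the little disks act on $D$ through the operad that only remembers the crossing numbers of a braid. On that operad, an element of the Grothendieck--Teichm\"uller group acts by its cyclotomic character, and this is compensated by $\rho_u$. In contrast with Tamarkin's proof, no rigidity statement about polyvector fields is needed, and this is what lets us work in all arities. The obstruction in Theorem C is computed by a separate and elementary argument, from the fact that the $p$-th power of a derivation is a derivation.

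Deducing formality from an automorphism of the right weight goes back to Sullivan \cite{Su}. The method was developed for operads in \cite{GNPR,Pe} and in positive characteristic in \cite{CH,BH}. That the Grothendieck--Teichm\"uller group should act on deformation quantizations was proposed by Kontsevich \cite{K99}; see \cite{Wi} for characteristic zero. Our action by crossing numbers is a discrete form of the angle functions and graph operations of \cite{K03}.

\section{Polydifferential cochains}\label{sec:cochains}

A $k$-multilinear map between $A$-modules is \emph{polydifferential} if its restriction to any finitely generated submodules is $A^q$-multilinear for some power $q$ of $p$. On finitely generated modules this is Grothendieck's notion. Since $A$ is finite over $kA^q$, such maps are closed under composition and extend uniquely to localizations.

The module $D^j$ consists of the polydifferential maps $A^{\otimes j}\to A$ that vanish when one argument is $1$. Let $\circ$ and $[-,-]$ be Gerstenhaber's product and bracket. The Hochschild differential $d=[m,-]$ is $A$-linear. We have
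\begin{equation}\label{eq:bianchi}
F(\gamma)=d\gamma+\gamma\circ\gamma,\qquad dF(\gamma)+[\gamma,F(\gamma)]=0.
\end{equation}
The antisymmetrized associator of any product is minus the Jacobiator of its commutator. In particular $\alt(\gamma\circ\gamma)=-J(\alt\gamma)$.

If $A$ has coordinates, it carries the divided derivatives $\partial^{(\alpha)}$, $\alpha\in\mathbb N^d$. Let $\Gamma_j$ be the divided power algebra over $\FF_p$ on $j$ vector variables $\xi_1,\dots,\xi_j$, each with $d$ components. The polydifferential maps $A^{\otimes j}\to A$ are identified with $A\otimes\Gamma_j$ by letting $\xi_s^{[\alpha]}$ act as $\partial^{(\alpha)}$ on the $s$-th argument. Then $D$ is the normalization of $A\otimes\Gamma_\bullet$, and $\rho_u$ is the substitution $\xi_s\mapsto u\xi_s$. The complex $\Gamma_\bullet$ computes $\mathrm{Ext}_{\FF_p[x]}(\FF_p,\FF_p)$, which is an exterior algebra. Thus $\rho_u$ acts on $H^j(D)$ by $u^j$.

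By this computation and localization, $\alt$ identifies $H^j(D)$ with $\Theta^j$ for every smooth $A$. By the Hochschild--Kostant--Rosenberg theorem, the inclusion of $D$ in the full Hochschild complex is then a quasi-isomorphism. The usual induction on the powers of $\mm$ shows that every flat deformation of $A$ is isomorphic to one of the form $m+\gamma$ with $\gamma\in\mm\otimes D^2$.

\begin{lem}\label{lem:split}
There are $A$-linear decompositions $D^j=B^j\oplus\Theta^j\oplus K^j$ such that $d$ vanishes on $B^j\oplus\Theta^j$ and maps $K^j$ isomorphically to $B^{j+1}$. They can be chosen invariant under a given $A$-linear automorphism of the complex $D$ whose order divides $p-1$.
\end{lem}

\begin{proof}
The modules $\Theta^j$ are projective, and so are the $D^j$, by the order filtration. Let $B^j$ be the coboundaries. The exact sequences $0\to B^j\oplus\Theta^j\to D^j\to B^{j+1}\to0$ give $\mathrm{pd}\,B^j\leq\max(\mathrm{pd}\,B^{j+1}-1,0)$. Since $A$ has finite global dimension, all the $B^j$ are projective. For the last claim, apply this argument to each eigenspace.
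\end{proof}

A \emph{formal map} $V\to W$ is a series $\sum_{n\geq1}\phi_n(v,\dots,v)$ with $\phi_n$ multilinear. We identify two formal maps if they induce the same map $\mm\otimes V\to\mm\otimes W$ for every Artin ring. A formal map is invertible as soon as its linear term is.

\section{Operations on Hochschild cochains}\label{sec:operations}

In Sections \ref{sec:operations}--\ref{sec:jacobi} we assume that $A$ has coordinates. Our operads have no operations of arity zero. Complexes are graded cohomologically, and dg-operads are over $\FF_p$. We write $\End(D)$ for the dg-operad of polydifferential operations on $D$.

\medskip
Let $\cO$ be a colored operad in sets, with colors $q\geq0$, whose category of unary operations is the simplex category. The sets $\cO(q_1,\dots,q_n;q)$ are simplicial in each $q_i$ and cosimplicial in $q$. Let $|\cO|(n)$ be the product totalization of the cosimplicial complex of normalized chains $q\mapsto N\cO(\bullet,\dots,\bullet;q)$. These complexes form a dg-operad, the \emph{condensation} of $\cO$, and it acts on the normalization of any $\cO$-algebra in vector spaces \cite[Section 1]{BB}, \cite{MS}. The constant algebra $\FF_p$ gives an augmentation from $|\cO|$ to the commutative operad.

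\begin{defn}[\cite{MS,BB}]
An element of $\cL(q_1,\dots,q_n;q)$ is a linear order on $T=[q_1]\sqcup\dots\sqcup[q_n]$ together with a monotone map $\varphi:T\to[q]$. The order must extend the given orders and contain no pattern $i\dots j\dots i\dots j$ with $i\neq j$, where $i$ stands for an element of $[q_i]$. To insert $(T',\varphi')$ in the $i$-th slot, replace each $s\in[q_i]$ by the ordered set $\varphi'^{-1}(s)$.
\end{defn}

This is the second stage of the lattice path operad, which governs nonsymmetric operads with multiplication \cite[Section 2]{BB}. The partial composition $\circ_s$ is the element of $\cL(q_1,q_2;q_1+q_2-1)$ that places $[q_2]$ between $s-1$ and $s$. Its map $\varphi$ sends $t\in[q_2]$ to $t+s-1$, and it sends $t\in[q_1]$ to $t$ if $t<s$ and to $t+q_2-1$ otherwise. The signed sum of these is an element $\circ\in|\cL|(2)$ of degree $-1$. Gerstenhaber's identities follow from the axioms of an operad with multiplication \cite{GV}, so they hold in $|\cL|$. Thus $\circ$ is a pre-Lie product for the shifted grading, and its differential is, up to sign, the commutator of the cup product.

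\begin{defn}
An element of $\cM(q_1,\dots,q_n;q)$ consists of monotone maps $\varphi_i:[q_i]\to[q]$ and arbitrary functions $w_{ij}:[q_i]\to\ZZ$, for $i\neq j$. Inserting $(\varphi',w')$ in the $i$-th slot of $(\varphi,w)$ gives
\[\varphi_a=\varphi_i\varphi'_a,\qquad w_{ab}=w'_{ab},\qquad w_{aj}=w_{ij}\varphi'_a,\qquad w_{ja}=w_{ji},\]
where $a,b$ are inner indices and $j\neq i$ is an outer index. The remaining data are unchanged.
\end{defn}

The constant functions $w_{ij}$ form an operad in abelian groups $G$, with $G(n)=\ZZ^{n(n-1)}$ and basis $t_{ij}$. It acts on $\cM$ by translation, compatibly with composition. For an integer $u$, multiplying all the $w_{ij}$ by $u$ defines compatible endomorphisms $\psi^u$ of $\cM$ and $G$.

We let $(\varphi,w)$ act on cochains $c_i\otimes P_i\in A\otimes\Gamma_{q_i}$ as follows. Take new vector variables $\lambda_1,\dots,\lambda_n$, and substitute
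\begin{equation}\label{eq:action}
\sum_{\varphi_i(s-1)<t\leq\varphi_i(s)}\xi_t+\sum_{j\neq i}\big(w_{ij}(s)-w_{ij}(s-1)\big)\lambda_j
\end{equation}
for the $s$-th variable of $P_i$. Multiply the $n$ resulting divided power polynomials. Finally, replace each monomial $\prod_j\lambda_j^{[\alpha_j]}$ by $\prod_j\partial^{(\alpha_j)}c_j$.

\begin{prop}\label{prop:action}
This makes $A\otimes\Gamma_\bullet$ an $\cM$-algebra and gives a $G$-invariant map $|\cM|\to\End(D)$. For $u$ prime to $p$ and $\mu\in|\cM|(n)$, we have
\[(\psi^u\mu)(f_1,\dots,f_n)=\rho_u^{-1}\mu(\rho_uf_1,\dots,\rho_uf_n).\]
Moreover, the augmentation $|\cM|(n)\to\FF_p$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Suppose that the $i$-th input is the result of an operation $(\varphi',w')$. By the Leibniz rule, $\lambda_i$ then acts as the sum of the inner variables $\lambda_a$, which accounts for $w_{ja}=w_{ji}$. Substituting \eqref{eq:action} in the inner formula produces telescoping sums, which account for $\varphi_a$ and $w_{aj}$. So we have an action. The unary operations give the Hochschild cosimplicial structure.

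Each operation is polydifferential, and on inputs of given degrees a homogeneous element of $|\cM|$ is a finite combination of operations. The $G$-invariance and the displayed formula are visible in \eqref{eq:action}.

Finally, $\cM(\bullet,\dots,\bullet;q)$ is the external product of $n$ copies of the contractible simplicial set $\Delta[q]\times(E\ZZ)^{n-1}$, and product totalization preserves levelwise quasi-isomorphisms.
\end{proof}

\section{Relation to braids}\label{sec:braids}

We compare $\cL$ and $\cM$ by Berger's method of complete graphs \cite{Be}, in the form used in \cite{MS,BB}.

Let $\cP$ be an operad in small categories. Suppose that we are given functors $X$ from $\cP(n)$ to complexes, with natural composition maps $X(\kappa)\otimes X(\kappa')\to X(\kappa\circ_i\kappa')$, units and symmetries satisfying the operad axioms. Then $[r]\mapsto\bigoplus_{\kappa_0\to\dots\to\kappa_r}X(\kappa_0)$ is a simplicial dg-operad. Its normalized total complex $X^h$ is a dg-operad through the shuffle map. For $X=\FF_p$ this is $C_*(\cP)$, the chains on the nerve of $\cP$.

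We regard $G$ as an operad in groupoids with one object, and we write $\cM^h$ for the dg-operad obtained from its action on $|\cM|$. By Proposition \ref{prop:action}, $\cM^h$ acts on $D$ through the coinvariants of $|\cM|$, and $\cM^h\to C_*(G)$ is a quasi-isomorphism that commutes with $\psi^u$.

Let $\CoB$ be the operad of colored braids. The objects of $\CoB(n)$ are the linear orders on $\{1,\dots,n\}$, its morphisms are braids, and composition is cabling. Our convention is that, in a positive crossing, the strand moving to the left is on top. Let
\[\nu:\CoB\to G\]
be the map whose $t_{ij}$-coordinate is the signed number of crossings of strand $i$ over strand $j$. These numbers are invariant under the braid relations and compatible with cabling, so $\nu$ is a map of operads.

\begin{prop}\label{prop:comparison}
There is a commutative diagram of dg-operads
\[\xymatrix{|\cL|&\cL^h\ar[l]\ar[r]\ar[d]&C_*(\CoB)\ar[d]^{\nu}\\&\cM^h\ar[r]^-{\sim}&C_*(G)}\]
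in which $\cL^h\to|\cL|$ is a surjective quasi-isomorphism. The action of $\cL^h$ on $D$ factors through $|\cL|$, and $\circ$ acts as Gerstenhaber's product. Moreover, the homotopy orbits of $\Sigma_n$ on $|\cL|(n)$ agree with the strict ones.
\end{prop}

\begin{proof}
Let $\cK(n)$ be the set of pairs $\kappa=(\prec,S)$, where $\prec$ is a linear order on $\{1,\dots,n\}$ and $S$ is a set of two-element subsets. Put $(\prec,S)\leq(\prec',S')$ if $S\subset S'$ and the orders agree on every pair outside $S'\setminus S$. These posets form an operad: after insertion in the $i$-th slot, a pair $\{a,j\}$ with $a$ inner and $j$ outer inherits the data of $\{i,j\}$.

An operation $\mu$ of $\cL$ determines $\kappa(\mu)\in\cK(n)$. Its order is that of first appearances in $T$, and $S$ consists of the pairs for which a pattern $i\dots j\dots i$ occurs. Under insertion in the $i$-th slot, a separated pair $\{i,j\}$ gives pairs $\{a,j\}$ that are separated in the same order. A nested pair gives pairs that are either nested in the same way or separated. Hence $\kappa(\mu\circ_i\mu')\leq\kappa(\mu)\circ_i\kappa(\mu')$.

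Put $\cL_\kappa=\{\mu:\kappa(\mu)\leq\kappa\}$, and let $\cL^h$ be the dg-operad associated with $\kappa\mapsto|\cL_\kappa|$. Only the faces of the inputs can change $\kappa(\mu)$. So, as graded vector spaces, $|\cL_\kappa|=\bigoplus_{\kappa'\leq\kappa}Y_{\kappa'}$, where $Y_{\kappa'}$ is the part supported on $\kappa(\mu)=\kappa'$. Each finite poset $\{\kappa:\kappa\geq\kappa'\}$ is contractible, and therefore $\cL^h\to|\cL|$ is a surjective quasi-isomorphism. If we filter $|\cL|(n)$ by the cardinality of $S$, the graded pieces are sums of complexes $Y_\kappa$ that $\Sigma_n$ permutes freely. This proves the last claim.

Define $\cK\to\CoB$ by sending $(\prec,S)\leq(\prec',S')$ to the positive permutation braid from $\prec$ to $\prec'$. Along a chain in $\cK(n)$, each pair changes its order at most once, so this is a functor. It is compatible with cabling. Together with the augmentations, it gives the map $\cL^h\to C_*(\CoB)$.

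For $\kappa=(\prec,S)$, define $\iota_\kappa:\cL_\kappa\to\cM$ as follows. Let $\varphi_i$ be the restriction of $\varphi$ to $[q_i]$. If $i\prec j$, then no element of $[q_i]$ lies between two elements of $[q_j]$, and we set
\[w_{ji}=0,\qquad w_{ij}(s)=\begin{cases}0&\text{if $s$ comes before $[q_j]$,}\\1&\text{if $s$ comes after $[q_j]$.}\end{cases}\]
These maps respect composition. Indeed, after insertion in the $i$-th slot, an element of $T'$ has the same position relative to $[q_j]$ as its image in $[q_i]$.

Now let $\kappa\leq\kappa'$ and $\mu\in\cL_\kappa$. The operations $\iota_\kappa(\mu)$ and $\iota_{\kappa'}(\mu)$ differ only on the pairs with $i\prec j$ and $j\prec'i$. For such a pair, $[q_i]$ lies entirely before $[q_j]$, so $w_{ij}$ stays $0$ and $w_{ji}$ changes from $0$ to $1$. Thus $\iota_{\kappa'}(\mu)$ is the translate of $\iota_\kappa(\mu)$ by the crossing numbers of the braid attached to $\kappa\leq\kappa'$. This gives $\cL^h\to\cM^h$ and the commutativity of the square.

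Since $G$ acts trivially on operations on $D$, the action of $\cL^h$ factors through $|\cL|$. For $\circ_s$, formula \eqref{eq:action} substitutes $\xi_s+\dots+\xi_{s+q_2-1}+\lambda_2$ in the $s$-th variable of $P_1$. This is the Leibniz rule for the composite of two polydifferential operators.
\end{proof}

\section{Master equations}\label{sec:master}

In characteristic zero we would now work with $L_\infty$-structures. To avoid factorials, we work with the Maurer--Cartan equation itself.

Let $P$ be a dg-operad and let $x$ be a variable of degree $2$. Write
\[P\langle x\rangle=\prod_{n\geq1}(P(n)\otimes x^{\otimes n})_{\Sigma_n}\]
for the completed free algebra, and call $n$ the \emph{weight}. For $g,y\in P\langle x\rangle$, let $g'_x(y)$ be the image of $g$ under the derivation $x\mapsto y$.

\begin{defn}
A \emph{master equation} over $P$ is an element $e=\sum_{n\geq2}e_n$ of degree $3$ such that $\partial_e:g\mapsto dg-g'_x(e)$ has square zero, that is, $de=e'_x(e)$. A \emph{substitution} is an element $g=x+\sum_{n\geq2}g_n$ of degree $2$. It \emph{carries $e$ to $\tilde e$} if $\partial_eg=-\tilde e(g)$, and we then write $e\sim\tilde e$.
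\end{defn}

Substitutions are automorphisms of the graded algebra $P\langle x\rangle$, and they act on master equations by conjugating $\partial_e$. The substitution $x+g_n$ replaces $e_n$ by $e_n-dg_n$ and does not change the lower weights. For $u\in\FF_p^\times$, we let $u\cdot e=\sum u^{n-1}e_n$.

If $B$ is a $P$-algebra and $\gamma\in\mm\otimes B^2$, put $F_e(\gamma)=d\gamma+e(\gamma)$. When $g$ carries $e$ to $\tilde e$, the Leibniz rule gives
\begin{equation}\label{eq:carry}
F_{\tilde e}(g(\gamma))=g'_\gamma(F_e(\gamma)).
\end{equation}
By Gerstenhaber's identities, $x\circ x$ is a master equation over $|\cL|$. For this master equation and $B=D$, the map $F_e$ is the associator $F$.

\begin{lem}\label{lem:lift}
Let $P$ be a dg-operad.
\begin{enumerate}
\item Suppose that $H^3(P\langle x\rangle)$ vanishes in weights $\geq3$. If $e_2$ and $\tilde e_2$ are cohomologous, then $e\sim\tilde e$.
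\item Let $P\to P'$ be a surjection such that $P\langle x\rangle\to P'\langle x\rangle$ is a quasi-isomorphism. Then every master equation over $P'$ lifts to $P$, and the map on equivalence classes is a bijection.
\end{enumerate}
\end{lem}

\begin{proof}
In weight $n$, the condition on $e$ reads $de_n=c_n$, where $c_n$ depends only on $e_2,\dots,e_{n-1}$. If the conditions of lower weight hold, then $c_n$ is a cocycle, because $\partial_e$ commutes with $\partial_e^2$. If two master equations agree below weight $n$, their difference in weight $n$ is a cocycle. When this cocycle is exact, a substitution $x+g_n$ removes it. The infinite composite of these substitutions converges, which proves (1).

In (2), the kernel of $P\langle x\rangle\to P'\langle x\rangle$ is acyclic. So we can lift a master equation one weight at a time, and any two lifts are equivalent by the argument just given. Since substitutions lift as well, the claim follows.
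\end{proof}

Let $\cE$ be the Barratt--Eccles dg-operad, so that $(P(n)\otimes\cE(n))_{\Sigma_n}$ computes homotopy orbits. We write $\ME(P)$ for the set of equivalence classes of master equations over $P\otimes\cE$.

\begin{lem}\label{lem:invariance}
The functor $\ME$ takes quasi-isomorphisms to bijections.
\end{lem}

\begin{proof}
For surjections this is Lemma \ref{lem:lift}. In general, factor $P\to P'$ through the operad $P''$ obtained by freely adjoining to $P$ contractible complexes of free $\Sigma_n$-modules that surject onto $P'$. As there are no operations of arity zero, $P\to P''$ is a quasi-isomorphism \cite{BM}. Then $P''\to P'$ and the retraction $P''\to P$ are surjective quasi-isomorphisms.
\end{proof}

\section{The Grothendieck--Teichm\"uller symmetry}\label{sec:gt}

Theorem D is trivial for $p=2$. In this section $p$ is odd and $u$ is an integer prime to $p$.

Let $\PaB$ be the operad of parenthesized braids. Forgetting parentheses gives a map $\PaB\to\CoB$ that is an equivalence of groupoids in each arity. The morphisms of $\PaB$ are generated by the associator $\alpha$ and the braiding $\beta$, and $\alpha$ satisfies the pentagon identity \cite{Fr}. A hat denotes pro-$p$ completion. For a profinite groupoid, $C_*$ denotes the inverse limit of the chains on the nerves of its finite quotients. We use the following two facts, for which we refer to \cite{Dr} and \cite[Sections 3, 6 and 7]{BH}.
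\begin{itemize}
\item Pure braid groups and finitely generated abelian groups are $p$-good. Hence $C_*(\PaB)\to C_*(\widehat{\PaB})$ and $C_*(G)\to C_*(\widehat G)$ are quasi-isomorphisms.
\item The group $\GT_p$ of automorphisms of $\widehat{\PaB}$ that fix the objects surjects onto $\ZZ_p^\times$, through its action on the vertex group $\ZZ_p$ in arity two.
\end{itemize}
Choose $\sigma\in\GT_p$ with image $u$.

\begin{lem}\label{lem:square}
The maps of operads $\nu\sigma$ and $\psi^u\nu$ from $\PaB$ to $\widehat G$ induce the same map $\ME(C_*\PaB)\to\ME(C_*\widehat G)$.
\end{lem}

\begin{proof}
Since $\widehat G$ is an operad in abelian groups, the difference $f=\nu\sigma-\psi^u\nu$ is a map of operads. Write $f(\alpha)=\sum a_{ij}t_{ij}$. Comparing the coefficients of $t_{12}$, $t_{34}$ and $t_{14}$ in the pentagon gives
\[a_{12}=2a_{12},\qquad a_{23}=2a_{23},\qquad 2a_{13}=a_{13}.\]
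The same holds with the indices reversed, so $f(\alpha)=0$. By the choice of $\sigma$, the map $f$ kills the full twist. Hence $f(\beta)=c(t_{21}-t_{12})$ for some $c\in\ZZ_p$.

For an object $z$ with underlying order $\prec$, put $\theta(z)=c\sum_{i\prec j}t_{ij}$. This is compatible with the operad structure, and $f(z\to z')=\theta(z')-\theta(z)$ because this holds for $\alpha$ and $\beta$. So $\theta$ is an operadic natural isomorphism between the two maps, that is, a map from $\PaB$ to the operad of arrow groupoids of $\widehat G$. The source and target maps of that operad have a common section, which is a quasi-isomorphism on chains. By Lemma \ref{lem:invariance}, they agree on $\ME$.
\end{proof}

\begin{prop}\label{prop:key}
Let $e=x\circ x$, regarded as a master equation over $\End(D)$. There is a substitution over $\End(D)$ that carries $u\cdot e$ to $\rho_u^{-1}e(\rho_ux)$.
\end{prop}

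\begin{proof}
By Proposition \ref{prop:comparison} and Lemma \ref{lem:lift}, the master equation $x\circ x$ over $|\cL|$ lifts to $\cL^h\otimes\cE$. Let $e_\cM\in\ME(\cM^h)$ and $e_\PaB\in\ME(C_*\CoB)\cong\ME(C_*\widehat{\PaB})$ be the images of a lift.

In weight $n$, the group $H^3$ of the free algebra over $C_*(\widehat{\PaB})\otimes\cE$ is $H_{2n-3}(B_n;\FF_p)$, where $B_n$ is the braid group. It vanishes for $n\geq3$, since $B_n$ has cohomological dimension $n-1$. For $n=2$ it is generated by the full twist, so $\sigma$ acts on it by $u$. Lemma \ref{lem:lift} therefore gives $\sigma e_\PaB=u\cdot e_\PaB$.

By Lemma \ref{lem:square}, the classes $\psi^ue_\cM$ and $u\cdot e_\cM$ have the same image in $\ME(C_*\widehat G)$. They are equal, because $\cM^h\to C_*(\widehat G)$ is a quasi-isomorphism. Now apply the map $\cM^h\otimes\cE\to\cM^h\to\End(D)$ and Proposition \ref{prop:action}.
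\end{proof}

\begin{proof}[Proof of Theorem D]
Let $g$ be the substitution of Proposition \ref{prop:key}. Equation \eqref{eq:carry} reads
\[\rho_u^{-1}F(\rho_ug(\gamma))=g'_\gamma(u^{-1}F(u\gamma)).\]
So we can take $\Psi(\gamma)=\rho_ug(\gamma/u)$ and $\Psi'_\gamma=u^{-1}\rho_ug'_{\gamma/u}$.
\end{proof}

\section{The deformed Jacobi identity}\label{sec:jacobi}

Let $u$ generate $\FF_p^\times$ and put $\Lambda=u^{-1}\rho_u$. Then $\Lambda^{p-1}=\id$, and $\Lambda$ acts on $\Theta^j$ by $u^{j-1}$. We first make the symmetry linear.

\begin{lem}\label{lem:linear}
There are a formal automorphism $\Phi$ of $D^2$ and a formal family $\Phi'_\gamma$ of linear automorphisms of $D^3$, both polydifferential and with leading term the identity, such that the formal map $\tilde F$ defined by $\tilde F(\Phi(\gamma))=\Phi'_\gamma(F(\gamma))$ commutes with $\Lambda$.
\end{lem}

\begin{proof}
View the pair $(\Psi,\Psi')$ as the formal automorphism $Z(\gamma,y)=(\Psi(\gamma),\Psi'_\gamma y)$ of $D^2\times D^3$. It preserves the graph of $F$, and $Z^{p-1}$ is tangent to the identity.

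If a formal automorphism agrees with the identity below degree $n\geq2$, then its $p$-th power does so below degree $n+1$. Since $Z^{p^{r+1}}=Z^{p^r}(Z^{p-1})^{p^r}$, the sequence $Z^{p^r}$ stabilizes in each degree. Its limit $Z_\infty$ preserves the graph of $F$, has linear term $\Lambda$, and satisfies $Z_\infty^{p-1}=\id$. The average
\[(\Phi,\Phi')=\frac1{p-1}\sum_{i=0}^{p-2}\Lambda^{-i}Z_\infty^i\]
is tangent to the identity and conjugates $Z_\infty$ to $\Lambda$. It takes the graph of $F$ to the graph of $\tilde F$, which is therefore preserved by $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose a $\Lambda$-invariant decomposition as in Lemma \ref{lem:split}. The linear term of $\tilde F$ is $d$, which maps $K^2$ isomorphically to $B^3$. Solving degree by degree, we find a formal map $c:\Theta^2\to K^2$, without linear term, such that $c(\pi)$ is the unique solution in $\mm\otimes K^2$ of
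\[\pr_{B^3}\tilde F(\pi+c)=0.\]
By uniqueness, $c$ commutes with $\Lambda$. Put
\[U(\pi)=\Phi^{-1}(\pi+c(\pi)),\qquad \sum_{n\geq2}J_n(\pi)=-\pr_{\Theta^3}\tilde F(\pi+c(\pi)),\]
and let $U_n$ be the homogeneous components of $U$. All these maps are polydifferential. Commutation with $\Lambda$ gives $J_n(u\pi)=u^2J_n(\pi)$, so $J_n=0$ unless $n\equiv2$ modulo $p-1$. The lowest term of $F(U(\pi))$ is $dU_2(\pi)+U_1(\pi)\circ U_1(\pi)$, and its antisymmetrization is $-J(\pi)$. Thus $J_2=J$.

If $F(U(\pi))=0$, then clearly $\sum J_n(\pi)=0$. Conversely, suppose that $\sum J_n(\pi)=0$. Then $y=\tilde F(\pi+c(\pi))$ lies in $\mm\otimes K^3$. If $y$ lies in $\mm^r\otimes K^3$, then $F(U(\pi))\equiv y$ modulo $\mm^{r+1}$, and \eqref{eq:bianchi} gives $dy\equiv0$ modulo $\mm^{r+1}$. As $d$ is injective on $K^3$, it follows that $y\in\mm^{r+1}\otimes K^3$. Hence $y=0$, which proves (1).

For (2), take a deformation $m+\gamma$ with $\gamma\in\mm\otimes D^2$. Transporting the product along $\id+\eta$, with $\eta\in\mm^r\otimes D^1$, changes $\Phi(\gamma)$ by $\pm d\eta$ modulo $\mm^{r+1}$. By induction on $r$, we may assume that $\Phi(\gamma)$ has no component in $B^2$. Since $\tilde F(\Phi(\gamma))=0$, we then have $\Phi(\gamma)=\pi+c(\pi)$ for some $\pi$, so that $\gamma=U(\pi)$.
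\end{proof}

\begin{proof}[Proof of Corollary A]
Give $\partial_i$ the degree $-\deg x_i$. The action of $\cM$ preserves degrees. We may choose the decomposition of $D$ to be graded, by splitting the normalization of $\Gamma_\bullet$ in each multidegree. Then $J_n(\pi)$ is a sum of terms of degree at most $-ns$. But $\Theta^3$ vanishes in degrees less than $-3M$, so $J_n(\pi)=0$ for $n\geq p+1$. Thus $m+U(\hbar\pi)$ is associative.
\end{proof}

\section{Formality in low arities}\label{sec:formality}

We now prove Theorem B. We may assume that $A$ is a domain. If $p=2$, then (1) is Lemma \ref{lem:split}. For (2), choose a cocycle $\gamma_1$ with $\alt\gamma_1=\pi$. The obstruction at order two is the class of $\gamma_1\circ\gamma_1$, which is $-J(\pi)=0$. From now on $p$ is odd.

In this section, an $L_\infty$-structure on $V[1]$ is a square-zero coderivation of degree one of $\bigoplus_{0<n<p}\mathrm{Sym}^n(V[2])$, and morphisms are maps of these coalgebras. The symmetric groups involved have invertible order, so the homotopy transfer theorem holds with its usual formulas.

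The reversal
\[\tau(c)(a_1,\dots,a_j)=(-1)^{(j-1)(j-2)/2}c(a_j,\dots,a_1)\]
is an $A$-linear involution of $D$ that preserves $d$ and $\circ$. It acts on $\Theta^j$ by $(-1)^{j-1}$. Transfer along a $\tau$-invariant decomposition as in Lemma \ref{lem:split} gives an $L_\infty$-structure $Q=Q_2+\dots+Q_{p-1}$ on $\Theta[1]$, where $Q_2$ is the Schouten bracket, together with $L_\infty$-quasi-isomorphisms to and from $D[1]$. These are polydifferential and $\tau$-equivariant, and they are compatible with localization. We call \emph{isotopy} a coalgebra automorphism whose components are polydifferential and whose linear term is the identity.

\begin{lem}\label{lem:localformal}
If $A$ has coordinates, then $Q$ is conjugate to $Q_2$ by an isotopy.
\end{lem}

\begin{proof}
In weights less than $p$, polarization identifies master equations over $\End(D)$ with $L_\infty$-structures on $D[1]$, and substitutions with isotopies. So Proposition \ref{prop:key} gives a polydifferential $L_\infty$-automorphism of $D[1]$ with linear term $\Lambda$, where $u$ generates $\FF_p^\times$. Transfer it to an automorphism $Z$ of $(\Theta[1],Q)$ with linear term $\Lambda$.

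An $n$-ary operation $\eta$ on $\Theta$ of degree $r$ satisfies $\eta\Lambda^{\otimes n}=u^{1-n-r}\Lambda\eta$. The $n$-ary component of an isotopy has $r=2-2n$. Hence conjugating by the isotopy $\id+\eta_n$ changes $Z_n$ by $(u^{n-1}-1)\Lambda\eta_n$. Since $u^{n-1}\neq1$ for $2\leq n<p$, we can arrange that $Z=\Lambda$. The operation $Q_n$ has $r=3-2n$, so it now satisfies $(u^{n-2}-1)Q_n=0$. Thus $Q_n=0$ for $3\leq n<p$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $N$ be the coderivation that acts on $\mathrm{Sym}^n$ by $-n$, so that $[N,\eta]=(n-1)\eta$ for a coderivation $\eta$ of arity $n$. We look for a polydifferential coderivation $\zeta=\zeta_2+\dots+\zeta_{p-1}$ of degree zero with
\begin{equation}\label{eq:kaledin}
[N+\zeta,Q]=Q.
\end{equation}
Choose $f_i,g_i\in A$ such that $\sum f_ig_i=1$ and each $A[f_i^{-1}]$ has coordinates. Since $[N,Q_2]=Q_2$, conjugating $N$ by the isotopy of Lemma \ref{lem:localformal} gives a solution $\zeta^{(i)}$ over $A[f_i^{-1}]$. Let $q$ be a power of $p$ so large that $Q$ is $A^q$-multilinear and each $f_i^q\zeta^{(i)}$ preserves $\Theta$. Then $[-,Q]$ is $A^q$-linear and $\sum(f_ig_i)^q=1$. So $\zeta=\sum(f_ig_i)^q\zeta^{(i)}$ solves \eqref{eq:kaledin} over $A$. By averaging, we make it $\tau$-invariant.

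Conjugating $N+\zeta$ by $\id+\eta_n$ changes $\zeta_n$ by $-(n-1)\eta_n$. So a $\tau$-equivariant isotopy reduces us to the case $\zeta=0$. Then \eqref{eq:kaledin} says that $(n-2)Q_n=0$, that is, $Q=Q_2$. This proves (1), with $\tau$-equivariant maps $V_n$.

Let $\pi$ be a Poisson bracket and put $\gamma(\hbar)=\sum_{0<n<p}\hbar^nV_n(\pi,\dots,\pi)/n!$. Then $F(\gamma)\equiv\hbar^p\phi$ modulo $\hbar^{p+1}$, and $\phi$ is a cocycle by \eqref{eq:bianchi}. From $\tau\gamma(\hbar)=\gamma(-\hbar)$ we get $\tau\phi=-\phi$. But $\tau$ acts trivially on $\Theta^3$, so $\phi=-d\gamma_p$ for some $\gamma_p$. Then $m+\gamma+\hbar^p\gamma_p$ is a quantization of order $p$.
\end{proof}

\section{The first correction term}\label{sec:cartier}

In this section $k$ is perfect and $\pi$ is a symplectic bracket on $A$. The Cartier operator induces a ring isomorphism $C:H^*_{dR}(A)\to\Omega^*_A$, with $C(g^p)=g$ and $C(f^{p-1}df)=df$ \cite[Section 7]{Kz}.

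We identify forms with polyvectors by the algebra isomorphism $df\mapsto H_f$, and $\omega$ is the form that corresponds to $\pi$. The de Rham differential corresponds, up to sign, to the differential of Poisson cohomology. So we may speak of closed and exact polyvectors and apply $C$ to the closed ones. For a vector field $X$, let $X\ctr-$ be the operator on polyvectors that corresponds to $-\iota_X$. Then $X\ctr\pi=X$ and $H_f\ctr v=v(f,-,\dots,-)$.

For a linear operator $\delta$ and a bilinear operation $b$, we put
\[(\delta\cdot b)(y,z)=\delta b(y,z)-b(\delta y,z)-b(y,\delta z).\]
For a vector field acting on a bivector, this is the Lie derivative. The three terms are commuting operators on $b$, so $\delta^p\cdot b=(\delta\,\cdot)^pb$.

\medskip
Let $\cA$ be a quantization of order $p$, with product $*$, and let $\cB=\cA/\hbar^p$. Choose an alternating $k[\hbar]$-bilinear bracket $\Pi$ on $\cA$ with $\hbar\,\Pi(y,z)=y*z-z*y$, and put $\Delta_f=\Pi(f,-)$. On $\cB$, the bracket $\Pi$ is a derivation in each variable.

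Let $\delta$ be a $k[\hbar]$-linear derivation of $\cB$, with reduction $\bar\delta$ modulo $\hbar$. Since $\delta$ is a derivation of the commutator, $\hbar\,(\delta\cdot\Pi)=0$ on $\cB$. Hence
\[\delta\cdot\Pi=\hbar^{p-1}\epsilon(\delta)\]
for a bivector $\epsilon(\delta)$, and in particular $\bar\delta$ is closed. Taking $\delta=\Delta_f$, we see that the Jacobiator of $\Pi$ on $\cB$ is $\hbar^{p-1}o$, where $o$ is the trivector with $H_f\ctr o=\epsilon(\Delta_f)$. It is closed, by the Bianchi identity for the Jacobiator of an alternating bracket.

\begin{lem}\label{lem:obstruction}
The quantization $\cA$ extends to order $p+1$ if and only if $o=0$. By changing the coefficient of $\hbar^p$ in $*$, we can add any exact trivector to $o$.
\end{lem}

\begin{proof}
Extend $*$ to a bilinear product modulo $\hbar^{p+2}$. Its associator is $\hbar^{p+1}\phi$ for a Hochschild cocycle $\phi$, and $\alt\phi=-o$. An associative extension exists exactly when $\phi$ is exact, that is, when $o=0$. If we add to $*$ the product of $\hbar^p$ and a cocycle with antisymmetrization $v$, then $\Pi$ changes by $\hbar^{p-1}v$. So $o$ changes by the derivative of $J$ at $\pi$ in the direction $v$, which is the Poisson differential of $v$ up to sign.
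\end{proof}

\begin{lem}\label{lem:liftder}
For $f\in A$, there is a derivation $\delta_f$ of $\cB$ with $\bar\delta_f=f^{p-1}H_f$ such that $\epsilon(\delta_f)-\bar\delta_f\ctr o$ is closed and has Cartier image $H_f\cdot C\pi$.
\end{lem}

\begin{proof}
Put $\Delta=\Delta_f$ and $c_i=1/(i!\,(p-i)!)$ for $0<i<p$. Consider the integer polynomial
\[w(r,s)=\frac{r^p-s^p-(r-s)^p}{p\,(r-s)},\]
which satisfies $w(r,r)=r^{p-1}$. Let $w_f$ be its value on the commuting operators of left and right multiplication by $f$ in $\cA$, and put $W=w_f\Delta$. Then $W\equiv f^{p-1}H_f$ modulo $\hbar$. We claim that
\begin{equation}\label{eq:W}
(W\cdot b)(y,z)=w_f\big((\Delta\cdot b)(y,z)\big)+\hbar^{p-1}\sum_{0<i<p}c_i\,b(\Delta^iy,\Delta^{p-i}z)
\end{equation}
both for $b=*$ on $\cA$ and for $b=\Pi$ on $\cB$.

Write $w(r,t)-w(r,s)=(s-t)w_1$ and $w(r,t)-w(s,t)=(r-s)w_2$. Modulo $p$, we have
\begin{align*}
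(r-s)(s-t)(w_1+w_2)&=(r-t)w(r,t)-(r-s)w(r,s)-(s-t)w(s,t)\\
&=\sum_{0<i<p}c_i(r-s)^i(s-t)^{p-i}.
\end{align*}
Hence $w_1+w_2=\sum c_i(r-s)^{i-1}(s-t)^{p-i-1}$. Let a monomial $r^is^jt^l$ send a pair $(y,z)$ to $f^{*i}*y*f^{*j}*z*f^{*l}$. A factor $r-s$ then replaces $y$ by $\hbar\Delta y$, and a factor $s-t$ replaces $z$ by $\hbar\Delta z$. Therefore
\[w_f(\Delta y*z+y*\Delta z)-Wy*z-y*Wz=\hbar\,(w_1+w_2)(\Delta y,\Delta z),\]
which is \eqref{eq:W} for $b=*$. Antisymmetrizing and dividing by $\hbar$ gives the case $b=\Pi$.

Since $A$ is smooth, the algebra map $\sum_{i<p}t^iH_f^i/i!:A\to A[t]/t^p$ lifts to an algebra map
\[\phi=\sum_{i<p}t^iH_f^i/i!+t^pT:A\to A[t]/t^{p+1}.\]
This means that $(T\cdot m)(y,z)=\sum c_iH_f^iy\,H_f^{p-i}z$. By \eqref{eq:W}, the operator $\delta_f=W-\hbar^{p-1}T$ is a derivation of $\cB$, and
\[\epsilon(\delta_f)=f^{p-1}H_f\ctr o+v,\qquad v(y,z)=\sum_{0<i<p}c_i\,\pi(H_f^iy,H_f^{p-i}z)-(T\cdot\pi)(y,z).\]

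Extend $\phi$ to a $k[t]$-linear automorphism of $A[t]/t^{p+1}$. We have $\pi(\phi y,\phi z)=\phi\pi(y,z)+t^pv(y,z)$. So $\phi$ transports $\pi$ to $\pi-t^pv$, and hence it transports $\omega$ to $\omega+t^pv$, where $v$ is now read as a form. Thus $v$ is closed, and Lemma \ref{lem:flow} gives $Cv=H_f\cdot C\pi$.
\end{proof}

\begin{prop}\label{prop:epsilon}
For every $k[\hbar]$-linear derivation $\delta$ of $\cB$, the bivector $\epsilon(\delta)-\bar\delta\ctr o$ is closed, and
\begin{equation}\label{eq:epsilon}
C\big(\epsilon(\delta)-\bar\delta\ctr o\big)=(C\bar\delta)\cdot C\pi.
\end{equation}
\end{prop}

\begin{proof}
The derivations that satisfy the conclusion form an additive group. It contains the $\Delta_f$ and the $\hbar$-multiples of derivations, for which both sides vanish. It contains $\hbar^{p-1}X$ for any vector field $X$, since $\epsilon(\hbar^{p-1}X)=X\cdot\pi$ is exact. It contains the $\delta_f$ by Lemma \ref{lem:liftder}.

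Next we show that it is stable under multiplication by $g^{*p}$. Since $\mathrm{ad}(g^{*p})=\mathrm{ad}(g)^p$, this element is central in $\cB$, and $\Pi(g^{*p},-)=\hbar^{p-1}H_g^p$ on $\cB$. Therefore
\[\epsilon(g^{*p}*\delta)=g^p\epsilon(\delta)+H_g^p\wedge\bar\delta.\]
Lemma \ref{lem:contraction}, applied to $H_g$ and $\omega$, gives $C(H_g^p)=(C\pi)(g,-)$. Suppose that $\delta$ satisfies \eqref{eq:epsilon}, and put $Y=C\bar\delta$. The left side of \eqref{eq:epsilon} for $g^{*p}*\delta$ is then
\[g\,(Y\cdot C\pi)+(C\pi)(g,-)\wedge Y=(gY)\cdot C\pi,\]
as required.

By the Cartier isomorphism, every closed vector field has the form $H_f+\sum g_i^pf_i^{p-1}H_{f_i}$. So it is the reduction of a derivation in our group. If a derivation of $\cB$ has leading term $\hbar^jX$ with $j<p-1$, then $X$ is a closed vector field, because $\delta\cdot\Pi$ is divisible by $\hbar^{p-1}$. We can therefore subtract elements of the group from any derivation until it has the form $\hbar^{p-1}X$.
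\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Proposition \ref{prop:epsilon} to the derivation $\delta=\Delta_f^p$. We have $\bar\delta=H_f^p$ and $C\bar\delta=(C\pi)(f,-)$, so the right side of \eqref{eq:epsilon} is $H_f\ctr J(C\pi)$. From $\Delta_f^p\cdot\Pi=(\Delta_f\,\cdot)^p\Pi$ we get $\epsilon(\delta)=(H_f\,\cdot)^{p-1}(H_f\ctr o)$. By Lemma \ref{lem:contraction}, the left side is
\[C\big((H_f\,\cdot)^{p-1}(H_f\ctr o)-H_f^p\ctr o\big)=-H_f\ctr Co.\]
As $f$ is arbitrary, we conclude that
\[Co=-J(C\pi)\]
for every quantization $\cA$ of order $p$.

If $\pi$ has a quantization of order $p+1$, its truncation has $o=0$, so $C\pi$ is a Poisson bracket. Conversely, suppose that $J(C\pi)=0$. Theorem B provides some $\cA$, and its trivector $o$ is exact. Lemma \ref{lem:obstruction} then gives a quantization of order $p+1$.

Finally, if $A$ has coordinates, take for $\cA$ the product $m+U(\hbar\pi)$. By the proof of Theorem A, the coefficient of $\hbar^{p+1}$ in its associator has class $-J_{p+1}(\pi)$. Thus $o=J_{p+1}(\pi)$.
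\end{proof}

\begin{expl}\label{ex}
Let $A=k[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1},x_4]$. The vector fields
\[X=(1+x_2)x_1\partial_1-x_2\partial_2,\qquad Y=x_2\partial_2-x_1x_2\partial_1\]
commute, and $\pi=x_3\partial_3\wedge X+\partial_4\wedge Y$ is the bracket of the symplectic form
\[\omega=\frac{dx_3}{x_3}\wedge\Big(\frac{dx_1}{x_1}+dx_2\Big)+dx_4\wedge\Big(\frac{dx_1}{x_1}+dx_2+\frac{dx_2}{x_2}\Big).\]
All the terms are exact except the first, so $C\omega=\frac{dx_3}{x_3}\wedge\frac{dx_1}{x_1}$ and
\[C\pi=X\wedge\big(x_2\partial_4-(1+x_2)x_3\partial_3\big).\]
This bivector takes the values $x_2(1+x_2)x_3$, $-x_2^2$ and $0$ on $(x_2,x_3)$, $(x_2,x_4)$ and $(x_3,x_4)$. Hence $J(C\pi)(x_2,x_3,x_4)=-x_2^2x_3$. In every characteristic $p$, the bracket $\pi$ therefore has a quantization of order $p$ and none of order $p+1$.
\end{expl}

\appendix

\section{Two formulas for the Cartier operator}

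We write $L_X$ for the Lie derivative on forms. The first formula is known from \cite{BK}, where $p$ is odd. We include a proof that works for all $p$.

\begin{lem}\label{lem:contraction}
Let $X$ be a vector field and let $\theta$ be a closed form. Then $\iota_{X^p}\theta-L_X^{p-1}\iota_X\theta$ is closed, and its Cartier image is $\iota_XC\theta$.
\end{lem}

\begin{proof}
Put $I=\iota_{X^p}-L_X^{p-1}\iota_X$. Then $dI+Id=L_{X^p}-L_X^p=0$, so $I$ acts on de Rham cohomology. Let $\theta$ and $\theta'$ be closed, with $\theta$ of degree $i$, and put $a=\iota_X\theta$ and $a'=\iota_X\theta'$. Expand $L_X^{p-1}(a\theta'+(-1)^i\theta a')$, using $L_X\theta=da$, $L_X\theta'=da'$ and $\binom{p-1}{j}=(-1)^j$. This gives
\[I(\theta\theta')=I(\theta)\theta'+(-1)^i\theta I(\theta')-(-1)^i\,d\sum_{r+s=p-2}(-1)^sL_X^ra\;L_X^sa'.\]
So $CIC^{-1}$ is a derivation of $\Omega^*_A$. It vanishes on functions. On one-forms it agrees with $\iota_X$, by Cartier's formula
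\[\theta(X^p)-X^{p-1}(\theta(X))=\big((C\theta)(X)\big)^p\]
for closed one-forms $\theta$ \cite[Section 7]{Kz}. Hence $CIC^{-1}=\iota_X$.
\end{proof}

\begin{lem}\label{lem:flow}
Let $\phi$ be a $k[t]$-algebra automorphism of $A[t]/t^{p+1}$ with $\phi\equiv\id+tX$ modulo $t^2$. For every closed form $\theta$, we have
\[[\phi\theta]=[\theta]+t^pC^{-1}(L_XC\theta)\quad\text{in }H^*_{dR}(A)[t]/t^{p+1}.\]
\end{lem}

\begin{proof}
Both sides are ring homomorphisms in $[\theta]$, so it suffices to treat $g^p$ and $g^{p-1}dg$. Clearly $\phi(g)^p=g^p+t^p(Xg)^p$. The map $y\mapsto[y^{p-1}dy]$ is additive on $A[t]/t^{p+1}$, and it sends $t^iy$ to $t^{ip}[y^{p-1}dy]$. So it sends $\phi(g)$ to $[g^{p-1}dg]+t^p[(Xg)^{p-1}d(Xg)]$.
\end{proof}

\end{document}
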